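\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ph}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\kap}{\kappa}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\no}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\ind}{ind}
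\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\title[Degrees of freedom under large-scale forcing]
{Degrees of freedom and dissipative length scales for flows forced at large scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lower bounds are established for the number of degrees of freedom of the periodic Navier-Stokes system when the force is time-independent and acts only at large scales. In 2D, for every $\alpha>0$ there is a fixed finite set of Fourier modes which, for all large Grashof numbers $G$, supports a force whose global attractor has dimension at least $cG^{1/4-\alpha}$. The known lower bounds that grow with $G$ on the square torus move the force to ever smaller scales. The exponent $1/4$ is optimal for the unstable manifold of a fixed smooth flow. In 3D, the Landau-Lifshitz count $(\kap_0\lambda_\veps)^{-3}$, where $\lambda_\veps$ is the Kolmogorov length, is attained with a forcing wave-number that is only logarithmic in the Reynolds number. The 2D result comes from a weak instability of short Rossby waves trapped on a curved jet.
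\end{abstract}

\maketitle

\section{Introduction}
In the classical theory of turbulence, a fluid stirred at large scales is active at all scales down to a \textit{dissipation length} $\lambda_d$, below which viscosity takes over. Kolmogorov's theory in 3D and Kraichnan's theory \cite{kraich} in 2D predict, respectively,
\begin{align}\label{grail}
\lambda_d\sim\lambda_\veps:=(\nu^3/\veps)^{1/4},\qquad
\lambda_d\sim\lambda_\eta:=(\nu^3/\eta)^{1/6},
\end{align}
where $\nu$ is the viscosity and $\veps,\eta$ are the mean dissipation rates of energy and enstrophy. Landau and Lifshitz \cite{ll} read this as a count of degrees of freedom: there should be $(\kap_0\lambda_d)^{-n}$ of them in an $n$-dimensional box of side $2\pi/\kap_0$.

One half of this picture says that nothing happens below a certain scale, and it has been studied extensively. Following \cite{ft}, the radius of analyticity was used to bound $\lambda_d$ from below in \cite{dt,kuka}, and by Biswas, Jolly, Martinez and Titi \cite{bjmt}, whose turbulent flows are driven by a time-independent force with wave-numbers at most $\bar\kap$. The count of degrees of freedom was bounded from above in \cite{cft1,cft2}. In particular, the 2D global attractor $\A$ satisfies
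\begin{align}\label{cft}
\dim\A\ls G^{2/3}(1+\log G)^{1/3}
\end{align}
for $G\ge1$, where $G$ is the Grashof number.

The other half says that a large-scale force really does make the small scales active. Much less is known about it. The lower bounds on $\dim\A$ come from the instability of Kolmogorov flows found in \cite{ms}. Babin and Vishik \cite{bv1} let the torus become long. Liu \cite{liu} obtained $\dim\A\gs G^{2/3}$ on the square torus, with a force at wave-number $G^{1/3}$, which is the dissipation wave-number itself. In these examples the unstable waves are no shorter than the force, up to a constant. Hence they give no growth in $G$ when the domain and $\bar\kap$ are fixed, as they are in \cite{bjmt,fjmr}. For a force on the lowest modes the attractor is a single point \cite{mar}; see \cite{tsc,mgv} for more on the role of the forcing scale. To our knowledge, it has not been decided whether $\dim\A$ is bounded in terms of $\bar\kap/\kap_0$ alone. This is a form of the question, raised in Kolmogorov's seminar, of whether the dimension of attractors grows as the viscosity decreases (see \cite{arnold}).

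We show that the dimension grows like a power of $G$. For every $\alpha>0$ we find $\bar\kap$, independent of $G$, and time-independent forces with wave-numbers at most $\bar\kap$ such that
\begin{align}\label{intro2D}
\dim\A\gs G^{1/4-\alpha}.
\end{align}
The unstable modes responsible for \eqref{intro2D} have wave-numbers of order $G^{1/8}$, arbitrarily far above those of the force. In 3D we obtain the full Landau-Lifshitz count, that is, a steady state whose unstable manifold has dimension
\begin{align}\label{intro3D}
\sim(\kap_0\lambda_\veps)^{-3},
\end{align}
with $\bar\kap$ bounded by the square of the logarithm of the Reynolds number.

The 2D case is the harder one. There is no vortex stretching, so that a wave of large wave-number $k$ on a smooth flow can grow at most at the rate $k^{-2}$. Ordinarily shear destroys such a wave long before it has grown. We build a closed jet with a very flat maximum of angular velocity. The jet traps Rossby waves, and its geometry is chosen so that they gain enstrophy on each circuit. The gain exceeds the viscous loss $\nu k^2$ up to $k\sim\nu^{-1/4}$.

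Several ingredients have precedents. That Rossby wave action need not be conserved in a forced mean flow was observed at the formal level by Young and Rhines \cite{yr}. The scale $\nu^{-1/4}$ also corresponds to the bound on energy dissipation in \cite{ad}. Counting eigenvalues by clusters of quasimodes is familiar from the theory of resonances \cite{stef}. In 3D we use the elliptical instability \cite{bayly,wal} and the geometric optics of \cite{fv,lh}; see \cite{sf} for the vanishing viscosity limit of individual unstable eigenvalues. The limitations of our results are listed in Remark \ref{limits}.

\section{Preliminaries}\label{prelim}
We choose the unit of length so that $\kap_0=1$ and work on $\T^n=(\R/2\pi\Z)^n$, $n=2,3$. The Navier-Stokes system for mean-zero, divergence-free fields is
\begin{align}\label{nse}
u_t+\nu Au+B(u,u)=f,\qquad A=-\Delta,\quad B(u,v)=\mathcal P(u\cdot\nabla v),
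\end{align}
where $\mathcal P$ is the Helmholtz-Leray projection and $f$ is time-independent. We write $\no{\cdot}$ and $\ip\cdot\cdot$ for the complex $L^2$ norm and inner product, and $P_\kap$ for the projection onto the modes $|k|\le\kap$. The Grashof number is $G=\no f/\nu^2$. The 2D global attractor is $\A$ and the 3D weak attractor is $\A_w$ (see \cite{fmrt}).

Any smooth mean-zero, divergence-free field $u$ is a steady state of \eqref{nse} for
\begin{align}\label{force}
f=B(u,u)+\nu Au.
\end{align}
If $u=P_\kap u$, then $f=P_{2\kap}f$.

\begin{defn}
The \textit{instability index} $\ind(u,\nu)$ is the number of eigenvalues with positive real part, counted with algebraic multiplicity, of the linearized operator $v\mapsto-\nu Av-B(u,v)-B(v,u)$.
\end{defn}

The following is the unstable manifold theorem (cf. \cite{bv2}). It does not require $u$ to be hyperbolic.

\begin{prop}\label{manifold}
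Through a smooth steady state $u$ there passes a $C^1$ manifold of dimension $\ind(u,\nu)$, made of values of strong solutions that tend to $u$ as $t\to-\infty$. It is contained in $\A$ if $n=2$, and in $\A_w$ if $n=3$.
\end{prop}

In 2D we use the vorticity. Let $\{a,b\}=\partial_1a\,\partial_2b-\partial_2a\,\partial_1b$, $u=(-\partial_2\psi,\partial_1\psi)$ and $\omega=\Delta\psi$. The linearized operator becomes
\begin{align}\label{lin}
\LL=-T+Z\Delta^{-1}+\nu\Delta,\qquad T=\{\psi,\cdot\}=u\cdot\nabla,\quad Z=\{\omega,\cdot\}.
\end{align}
We let $\LL$ act on all of $L^2(\T^2)$, with domain $H^2$, by setting $\Delta^{-1}1=0$. Its range consists of mean-zero functions, so this does not change the nonzero eigenvalues. Both $T$ and $Z$ are skew-symmetric. Hence
\begin{align}\label{split}
\LL=-i\HH+K_0+\nu\Delta,\qquad\HH=-iT+K_1,
\end{align}
where
\[
K_1=\tfrac i2(Z\Delta^{-1}+\Delta^{-1}Z),\qquad K_0=\tfrac12(Z\Delta^{-1}-\Delta^{-1}Z)
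\]
are self-adjoint classical pseudodifferential operators of orders $-1$ and $-2$. Their principal symbols are
\begin{align}\label{symbols}
k_1=\beta/|\xi|^2,\qquad k_0=-\tfrac12\mathsf H_\beta\big(|\xi|^{-2}\big).
\end{align}
Here $i\beta$ is the symbol of $Z$, $|\xi|$ is the Euclidean length of the covector $\xi$, and $\mathsf H_\beta$ is the Hamilton vector field of $\beta$. In any coordinates $(x,y)$ with $\{x,y\}=1$,
\[
\beta=\omega_x\xi_2-\omega_y\xi_1,\qquad
\mathsf H_\beta=\beta_{\xi_1}\partial_x+\beta_{\xi_2}\partial_y-\beta_x\partial_{\xi_1}-\beta_y\partial_{\xi_2}.
\]
We use only the basic calculus: Sobolev boundedness, the symbol of a commutator, and the Calder\'on-Vaillancourt theorem (cf. \cite{zworski}). The notation $\ls$ suppresses constants independent of $\nu$, and $\sim$ means that both $\ls$ and $\gs$ hold.

\section{Main Theorems}\label{main}
We first state the 2D result.

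\begin{thm}\label{thm2D}
Let $n=2$ and $\alpha>0$. There is a mean-zero, divergence-free trigonometric polynomial $u$, independent of $\nu$, with the following property. For all sufficiently small $\nu$, the force \eqref{force} has $G\sim\nu^{-2}$, and
\begin{align}\label{ind2D}
\ind(u,\nu)\gs G^{1/4-\alpha}.
\end{align}
The vorticity $w$ of each eigenfunction counted in the proof of \eqref{ind2D} satisfies
\begin{align}\label{located}
\no w_{H^{-1}}\ls G^{-1/8}\no w,\qquad\no{\nabla w}\ls G^{1/8}\no w.
\end{align}
\end{thm}

The exponent $1/4$ cannot be improved by another choice of a fixed smooth flow.

\begin{prop}\label{upper}
Let $n=2$, let $u$ be smooth, and put $d=\ind(u,\nu)$. Then
\[
d^2\le C\nu^{-1}\no{\nabla^2\omega}_{L^\infty}\log(d+1),
\]
with $C$ absolute. For the flow of Theorem \ref{thm2D} this gives $d\ls G^{1/4}(\log G)^{1/2}$.
\end{prop}

In 3D the upper and lower bounds match exactly.

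\begin{thm}\label{thm3D}
Let $n=3$. For all sufficiently small $\nu$ there is a steady state $u_\nu$ of \eqref{nse} such that:
\begin{enumerate}
\item $f=P_{\bar\kap}f$ with $\bar\kap\ls\log^2(1/\nu)$, and $u_\nu$ and $f$ converge in $C^\infty$ as $\nu\to0$;
\item with $\veps=\nu\no{\nabla u_\nu}^2$ and $\lambda_\veps$ as in \eqref{grail},
\[
\ind(u_\nu,\nu)\sim\nu^{-3/2}\sim\lambda_\veps^{-3}.
\]
\end{enumerate}
\end{thm}

\subsection{Application to Dissipative Length Scales}
Call $\kap$ a \textit{resolving wave-number} if $P_\kap$ is injective on the attractor. If $\kap$ is not resolving, then the scales below $\kap^{-1}$ carry degrees of freedom of their own. By Proposition \ref{manifold} and invariance of domain, a continuous map into $\R^d$ that is injective on the attractor must have $d\ge\ind(u,\nu)$. Since $P_\kap$ has rank $O(\kap^n)$, we obtain the following two statements. In both, $\dim$ may be the topological, Hausdorff or fractal dimension.

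\subsubsection{3D Flows}
\begin{cor}
For the forces of Theorem \ref{thm3D}, $\dim\A_w\gs\lambda_\veps^{-3}$, and every resolving wave-number satisfies $\kap\gs\lambda_\veps^{-1}$.
\end{cor}

This remains true if $\A_w$ is replaced by its intersection with any neighborhood of $u_\nu$. So the Kolmogorov length of this steady state has to be resolved even to describe the flows close to it.

\subsubsection{2D Flows}
\begin{cor}
For every $\alpha>0$ there is $\bar\kap$ such that, for every sufficiently large $G$, some time-independent force $f=P_{\bar\kap}f$ with Grashof number $G$ has
\[
\dim\A\gs G^{1/4-\alpha}.
\]
Every resolving wave-number then satisfies $\kap\gs G^{1/8-\alpha/2}$.
\end{cor}

Here we used that $G$ depends continuously on $\nu$ in Theorem \ref{thm2D}. By rescaling time, the corollary also holds at any fixed viscosity. The same count bounds from below the dimension of any inertial manifold, and twice the number of nodes at which the velocity determines a point of $\A$.

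\begin{rmk}\label{limits}
We do not close the gap between \eqref{ind2D} and \eqref{cft}. Proposition \ref{upper} shows that this would require flows that themselves have fine structure. The 2D force is $f_0+\nu f_1$, with two fixed trigonometric polynomials $f_0\ne0$ and $f_1$. Its shape therefore converges as $G\to\infty$, but is not exactly constant. Our statements concern the global attractor, and not the attracting sets reached by typical data. Finally, resolving wave-numbers measure the dissipation length through degrees of freedom, whereas \cite{bjmt} measures it through the decay of the spectrum.
\end{rmk}

\section{Outline of Proofs of Main Theorems}\label{outline}
Theorem \ref{thm3D} follows from a trace formula, and its proof in Section \ref{proofs} can be read independently of the rest.

For Theorem \ref{thm2D}, we consider waves with $m$ crests along the jet, for each integer $m\sim\nu^{-1/4}$. We construct a space $V$ of such waves, of dimension almost $m$, on which $\LL$ amplifies at a rate $\sim m^{-2}$. Since $\LL$ is far from normal, this alone does not produce eigenvalues. We will use the following lemma.

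\begin{lem}\label{count}
Let $\LL$ generate a strongly continuous semigroup on a Hilbert space and have compact resolvent. Let $V\subset D(\LL)\cap D(\LL^*)$ be finite-dimensional, with orthogonal projection $\Pi$, and let $\RR\subset\mathbb C$ be a closed rectangle. Suppose that, for positive $\tau,C_1,\gamma_0,\delta_1$:
\begin{enumerate}
\item[(i)] $\no{(I-\Pi)\LL v}\le C_1\tau\no v$ and $\no{(I-\Pi)\LL^*v}\le C_1\tau\no v$ for $v\in V$;
\item[(ii)] for each unit vector $v\in V$, $\ip{\LL v}v$ lies in $\RR$, at distance at least $\gamma_0\tau$ from $\partial\RR$;
\item[(iii)] $\no w\le\delta_1(\no w+\tau^{-1}\no{(\LL-\lambda)w})$ for $w\in D(\LL)\cap V^\perp$ and $\lambda\in\partial\RR$.
\end{enumerate}
If $2\delta_1(1+C_1)\le1$ and $2\delta_1C_1^2<\gamma_0$, then $\LL$ has at least $\dim V$ eigenvalues in the interior of $\RR$.
\end{lem}

\begin{proof}
For $0\le t\le1$ let $\LL_t=\LL-t\,\Pi\LL(I-\Pi)-t(I-\Pi)\LL\Pi$. By (i), this is a bounded perturbation of $\LL$. Suppose that $\LL_t(v+w)=\lambda(v+w)$ with $v\in V$, $w\perp V$ and $\lambda\in\partial\RR$. Then
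\[
(I-\Pi)(\LL-\lambda)w=-(1-t)(I-\Pi)\LL v,\qquad\Pi(\LL-\lambda)v=-(1-t)\Pi\LL w.
\]
The first identity and (i) give $\no{(\LL-\lambda)w}\le C_1\tau(\no v+\no w)$. Hence $\no w\le2\delta_1C_1\no v$ by (iii). The second identity, with (i) and (ii), gives $\gamma_0\no v\le C_1\no w$. Thus $v=w=0$.

So $\partial\RR$ lies in the resolvent set of every $\LL_t$, and the rank of the Riesz projection is independent of $t$. The operator $\LL_1$ leaves $V$ invariant and equals $\Pi\LL$ there. By (ii), all eigenvalues of this restriction are inside $\RR$.
\end{proof}

In Section \ref{jet} we construct the flow and $V$, and verify (i) and (ii) with $\tau=m^{-2}$. In Section \ref{complement} we verify (iii).

\section{Estimates along a Jet}\label{jet}
\subsection{The flow}
Let $\phi$ be a smooth real function on $\T^2$ whose zero set $\Gamma$ is a simple closed curve on which $\nabla\phi\ne0$. Near $\Gamma$ there are action-angle coordinates
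\[
x\in\R/2\pi\Z,\qquad y=a(\phi),\qquad\{x,y\}=1,\qquad a(0)=0,\quad a'>0.
\]
Extend $a$ to $\R$ with $a'>0$. Then $y$ is a smooth function on $\T^2$ that vanishes only on $\Gamma$. Fix a small interval $I=(-y_1,y_1)$, so that the coordinates are smooth on the closure of the annulus $\NN=\{y\in I\}$.

Compute the symbols \eqref{symbols} with $\omega=-\Delta y$, and average them along $\Gamma$:
\begin{align}\label{qgamma}
\begin{split}
q(\sigma)&=\frac1{2\pi}\int_0^{2\pi}k_1(x,0;dx+\sigma\,dy)\,dx,\\
\gamma(\sigma)&=\frac1{2\pi}\int_0^{2\pi}k_0(x,0;dx+\sigma\,dy)\,dx.
\end{split}
\end{align}
These functions are Lipschitz and tend to zero as $|\sigma|\to\infty$. Up to powers of $m$, they are the frequency shift and the growth rate of the wave $e^{im(x+\sigma y)}$.

\begin{defn}
We call $\phi$ \textit{amplifying} if $q_0:=\sup q>0$, and $\gamma(\sigma)>0$ whenever $q(\sigma)=q_0$.
\end{defn}

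By Proposition \ref{exist} in the Appendix, there is an amplifying trigonometric polynomial $\phi$. We fix one. The set where $q=q_0$ is compact, and $q_0-q$ is bounded below outside any neighborhood of it. So there are $\gamma_0,A_0>0$ with
\begin{align}\label{gq}
\gamma(\sigma)\ge4\gamma_0-A_0\,(q_0-q(\sigma))\qquad\text{for all }\sigma\in\R.
\end{align}
We set $\theta=\min\{q_0/4,\gamma_0/(2A_0)\}$.

Fix an integer $N\ge2$ and $0<y_2<y_1$. Choose a smooth even function $\Omega_*$ such that $\Omega_*=1-y^{2N}$ near $0$, $\Omega_*'<0$ on $(0,y_2)$, and $\Omega_*=0$ for $|y|\ge y_2$. Let $\Psi_*$ be a primitive of $-a'\,\Omega_*\circ a$. Take polynomials $\Psi_\ell$ that converge to $\Psi_*$ in $C^\infty$ on the range of $\phi$ and have the same Taylor polynomial of degree $2N+1$ at $0$. They are obtained by approximating $\Psi_*^{(2N+2)}$ and integrating. Our stream function is the trigonometric polynomial
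\[
\psi=\Psi_\ell(\phi),
\]
where $\ell$ will be chosen large. For all large $\ell$ it has the following properties.
\begin{enumerate}
\item[(J1)] $\psi$ is bounded in each $C^s$, uniformly in $\ell$.
\item[(J2)] On $\NN$ we have $T=(1-W(y))\partial_x$, where $W\sim y^{2N}$ and $|W'|\ls|y|^{2N-1}$, uniformly in $\ell$.
\item[(J3)] For each $\delta>0$ there are $I_0=[-y_0,y_0]\subset I$ and $c_\delta>0$ such that, once $\ell$ is large enough, $|u|\le\delta$ outside $\{y\in I_0\}$, while $W<1$ and $W'/y^{2N-1}\ge c_\delta$ on $I_0$.
\end{enumerate}
Indeed, $W-(1-\Omega_*)$ vanishes to order $2N+1$ at $0$ and tends to zero in $C^\infty$. For (J3), take $y_0<y_2$ close to $y_2$.

Since $\psi=\text{const}-y+O(y^{2N+1})$ and $N\ge2$, the vorticity $\Delta\psi$ agrees with $-\Delta y$ on $\Gamma$, together with its first and second derivatives. Hence \eqref{qgamma} also holds for the symbols of $\psi$.

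\textit{In this section and the next, implicit constants are independent of $\ell$, $\delta$, $m$ and $\nu$, unless a subscript indicates otherwise.}

\subsection{Waves with $m$ crests}
Let $m$ be a large integer and put $\rho=m^{-1/N}$. Fix $\chi\in C_c^\infty(I)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Define the isometry $\iota:L^2(I)\to L^2(\T^2)$ by
\[
\iota\ph=(2\pi)^{-1/2}e^{imx}\ph(y)\quad\text{on }\NN,\qquad\iota\ph=0\quad\text{elsewhere}.
\]
Functions on $I$ are extended by zero to $\R$, and $D=-i\,d/dy$.

\begin{lem}\label{symb}
For integers $s\ge0$ and $\ph\in L^2(I)$,
\begin{align}\label{neg}
\no{\iota\ph}_{H^{-s}}\ls_sm^{-s}\no\ph.
\end{align}
Moreover,
\begin{align}\label{forms}
\begin{split}
&\big|m\ip{K_1\iota\chi\ph}{\iota\chi\ph}-\ip{q(D/m)\ph}\ph\big|\\
&\quad+\big|m^2\ip{K_0\iota\chi\ph}{\iota\chi\ph}-\ip{\gamma(D/m)\ph}\ph\big|
\ls\big(\no{y\ph}+m^{-1}\no\ph\big)\no\ph.
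\end{split}
\end{align}
\end{lem}

\begin{proof}
For \eqref{neg}, pair with a test function and integrate by parts $s$ times in $x$.

On the cylinder $(\R/2\pi\Z)\times\R$, the operator $\chi K_1\chi$ is the left quantization of $\chi^2k_1$, cut off near $\xi=0$, plus an operator of order $-2$. By \eqref{neg}, the latter contributes $O(m^{-1}\no\ph^2)$ to the first term of \eqref{forms}. By homogeneity, the former contributes $\ip{\tilde q(y,D/m)\ph}\ph$, where
\[
\tilde q(y,\sigma)=\frac{\chi(y)^2}{2\pi}\int_0^{2\pi}k_1(x,y;dx+\sigma\,dy)\,dx.
\]
We have $\tilde q(y,\sigma)=q(\sigma)+y\,r(y,\sigma)$, where $r$ is bounded with all its derivatives. Thus $r(y,D/m)$ is bounded on $L^2$ uniformly in $m$, and the estimate for $K_1$ follows. The proof for $K_0$ is the same, with all orders lowered by one.
\end{proof}

The motion across the jet is described by the bounded self-adjoint operator
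\begin{align}\label{Q}
\QQ=-m^2W+\KK,\qquad\KK=m\,\chi\,\iota^*K_1\iota\,\chi,
\end{align}
on $L^2(I)$. By \eqref{neg}, $\no\KK\le C_0$ for a constant $C_0$. Let $X$ be the space of $\ph\in H^1(\R)$ supported in $\supp\chi$, with the norm
\[
\no\ph_*=\no\ph+m^2\no{y^{2N}\ph}+m^{-1}\no{\ph'}.
\]
Observe that $\no{y^l\ph}\le\rho^l\no\ph_*$ for $0\le l\le2N$, and that
\begin{align}\label{cut}
\no{(1-\chi)\ph}\ls m^{-2}\no\ph_*.
\end{align}

Because the jet is not symmetric, $K_1$ does not preserve the number of crests. We correct for this as follows. For $\ph\in X$, expand
\[
R:=\chi K_1\iota\chi\ph=\sum_{j\in\Z}e^{ijx}R_j(y),
\]
and set
\[
\Phi=-\sum_{j\ne m}\frac{e^{ijx}R_j(y)}{j-m},\qquad J\ph=\iota\ph+\Phi.
\]

\begin{lem}\label{corr}
For $\ph\in X$,
\begin{gather}
\no\Phi\ls m^{-1}\no\ph,\qquad\no{K_0J\ph}\ls m^{-2}\no\ph,\qquad\no{J\ph}_{H^1}\ls m\no\ph_*,\label{J1}\\
\no{(\HH-m)J\ph-m^{-1}\iota\QQ\ph}\ls m^{-2}\no\ph_*.\label{J2}
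\end{gather}
If $\ph\in H^2$, then also $\no{J\ph}_{H^2}\ls m^2\no\ph_*+\no{\ph''}$.
\end{lem}

\begin{proof}
By \eqref{neg}, $\no\Phi\le\no R\ls m^{-1}\no\ph$. For $j\ne m$ we have $|j-m|(1+|j|)\ge m/2$. Hence
\begin{align}\label{Phineg}
\no\Phi_{H^{-1}}\ls m^{-1}\no R\ls m^{-2}\no\ph.
\end{align}
Also $\no\Phi_{H^s}\ls\no R_{H^s}\ls\no{\iota\chi\ph}_{H^{s-1}}$ for $s=1,2$. Together with \eqref{neg}, these bounds give \eqref{J1} and the last assertion.

Next we show that $K_1$ preserves concentration near $\Gamma$. Let $K^{(l)}$ be the $l$-fold commutator $[y,[y,\dots,K_1]]$, which has order $-1-l$. Then
\[
y^{2N}K_1=\sum_{l=0}^{2N}\binom{2N}lK^{(l)}y^{2N-l}.
\]
By \eqref{neg}, and since $m^{-1}\le\rho$ and $\rho^{2N}=m^{-2}$,
\begin{align}\label{weight}
\no{y^{2N}K_1\iota\chi\ph}\ls\sum_{l=0}^{2N}m^{-1-l}\rho^{2N-l}\no\ph_*\ls m^{-3}\no\ph_*.
\end{align}
We have $1-\chi\ls y^{2N}$ on $\T^2$. So \eqref{weight}, \eqref{cut} and \eqref{neg} give
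\[
(\HH-m)\iota\ph=-m\,\iota W\ph+R+O(m^{-3}\no\ph_*)\quad\text{in }L^2.
\]
By the definition of $\Phi$, $(-i\partial_x-m)\Phi=\iota\iota^*R-R$, and $\iota^*R=m^{-1}\KK\ph$. Therefore
\[
(\HH-m)\Phi=m^{-1}\iota\KK\ph-R+iW\partial_x\Phi+K_1\Phi.
\]
The last term is $O(m^{-2}\no\ph)$ by \eqref{Phineg}. Since $|j/(j-m)|\le m+1$, \eqref{weight} gives
\[
\no{W\partial_x\Phi}\ls m\no{WR}\ls m^{-2}\no\ph_*.
\]
Adding the two identities proves \eqref{J2}.
\end{proof}

\subsection{The trapped waves}
\begin{lem}\label{cluster}
For large $m$ there are $z_*\in(q_0-2\theta,q_0-\theta)$ and $g\gs(m\rho)^{-1}$ such that $\QQ$ has no spectrum in $(z_*-g,z_*+g)$. The spectral subspace $E$ of $\QQ$ for $(z_*,\infty)$ is contained in $X$, and
\begin{align}\label{Ereg}
\dim E\sim m\rho,\qquad\no\ph_*+m^{-2}\no{\ph''}\ls\no\ph\quad\text{for }\ph\in E.
\end{align}
\end{lem}

\begin{proof}
Let $E_0$ be the spectral subspace of $\QQ$ for $[q_0/2,\infty)$, and let $\ph\in E_0$. Since $\QQ\le C_0$, we have
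\[
\no{m^2W\ph}\le\no{\KK\ph}+\no{\QQ\ph}\ls\no\ph.
\]
Differentiating $e^{-tm^2W}e^{-t\QQ}\ph$ in $t$ gives
\begin{align}\label{sylv}
\ph=\int_0^\infty e^{-tm^2W}\KK\,e^{-t\QQ}\ph\,dt,\qquad\no{e^{-t\QQ}\ph}\le e^{-tq_0/2}\no\ph.
\end{align}
In particular, $\ph$ is supported in $\supp\chi$. By (J2), $|W'|\ls W^{1/2}$, so that
\[
|\partial_y^le^{-tm^2W}|\ls(1+t)m^l\qquad(l=0,1,2).
\]
Since $K_1$ has order $-1$,
\[
\no{(\KK\zeta)'}\ls m\no\zeta,\qquad\no{(\KK\zeta)''}\ls m^2\no\zeta+m\no{(\chi\zeta)'}.
\]
Thus \eqref{sylv} gives $\no{\ph'}\ls m\no\ph$ on $E_0$. We apply this to $e^{-t\QQ}\ph\in E_0$ and use \eqref{sylv} once more to get $\no{\ph''}\ls m^2\no\ph$. This proves the second part of \eqref{Ereg}, for all of $E_0$.

For a suitable constant $C$, every $\ph\in E_0$ has at least half of $\no\ph^2$ in $|y|\le C\rho$. Divide this interval into $O(m\rho)$ intervals of length at most $c/m$. If $c$ is small, the Poincar\'e inequality shows that no nonzero $\ph\in E_0$ has mean zero on all of them. Hence $\dim E_0\ls m\rho$. The interval $(q_0-2\theta,q_0-\theta)$ therefore contains a spectral gap of length $\gs(m\rho)^{-1}$, and we take $z_*$ to be its midpoint.

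For the lower bound, pick $\sigma_0$ with $q(\sigma_0)=q_0$. Place $\gs c\rho m/M$ disjoint translates of a smooth bump of width $M/m$ in $|y|\le c\rho$, and multiply them by $e^{im\sigma_0y}$. A unit vector $\ph$ in their span satisfies
\[
\no{(D/m-\sigma_0)\ph}\ls M^{-1},\qquad\ip{m^2W\ph}\ph\ls c^{2N}.
\]
Since $q$ is Lipschitz, \eqref{forms} gives
\[
\ip{\QQ\ph}\ph\ge q_0-C(M^{-1}+c^{2N}+\rho).
\]
This exceeds $q_0-\theta$ if $M$ is a large constant, $c$ is a small one, and $m$ is large. By the min-max principle, $\dim E\gs m\rho$.
\end{proof}

We can now define the space and the rectangle for Lemma \ref{count}:
\[
V=J(E),\qquad
\RR_m=\big\{t-i(m+z/m):\ 0\le t\le1/m,\ z_*\le z\le C_0+1\big\}.
\]
By \eqref{J1}, $\no{J\ph}=(1+O(m^{-1}))\no\ph$, so $\dim V=\dim E$ for large $m$.

\begin{lem}\label{iandii}
There are constants $\mu,C_1>0$ such that, if $m$ is large and $\nu m^4\le\mu$, then (i) and (ii) of Lemma \ref{count} hold for $V$ and $\RR_m$, with $\tau=m^{-2}$.
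\end{lem}

\begin{proof}
We may assume that $\mu\le1$. Let $v=J\ph$ with $\ph\in E$ and $\no\ph=1$. By Lemmas \ref{corr} and \ref{cluster}, $K_0v$ and $\nu\Delta v$ are $O(m^{-2})$ in $L^2$, and
\[
(\HH-m)v=m^{-1}J\QQ\ph+O(m^{-2}).
\]
Since $\QQ\ph\in E$ and $\LL^*=i\HH+K_0+\nu\Delta$, this proves (i). It also gives
\[
-\im\ip{\LL v}v/\no v^2=m+m^{-1}\ip{\QQ\ph}\ph+O(m^{-2}),
\]
where $z_*+g\le\ip{\QQ\ph}\ph\le C_0$. Now $g/m\gs m^{-2}/\rho$, which is much larger than $m^{-2}$. So the required distance from the two horizontal sides of $\RR_m$ holds for large $m$.

The real part is $\re\ip{\LL v}v=\ip{K_0v}v-\nu\no{\nabla v}^2=O(m^{-2})$, which takes care of the right side. For the left side, \eqref{forms} and $W\ge0$ give
\[
\ip{q(D/m)\ph}\ph\ge\ip{\QQ\ph}\ph-C\rho\ge q_0-2\theta-C\rho.
\]
We have $\no{v-\iota\chi\ph}\ls m^{-1}$, and $K_0v$ and $K_0\iota\chi\ph$ are both $O(m^{-2})$. Hence, by \eqref{forms} and \eqref{gq},
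\[
m^2\ip{K_0v}v\ge\ip{\gamma(D/m)\ph}\ph-C\rho\ge3\gamma_0-C'\rho.
\]
Finally, $m^2\nu\no{\nabla v}^2\le C\mu$. We fix $\mu$ so that $C\mu\le\gamma_0$. Then $\re\ip{\LL v}v\ge\gamma_0m^{-2}\no v^2$ for large $m$.
\end{proof}

\section{Estimating $\LL-\lambda$ on $V^\perp$}\label{complement}
Throughout this section,
\begin{align}\label{range}
\mu/16\le\nu m^4\le\mu.
\end{align}
For $w\in H^2$ and $\lambda=t-i(m+z/m)\in\RR_m$ we write
\[
F=(\LL-\lambda)w,\qquad\EE=\no w+m^2\no F.
\]

\begin{lem}\label{apriori}
For large $m$,
\begin{align}\label{ap}
m\no w_{H^{-1}}+m^{-1}\no{\nabla w}+m\no{(T-im)w}\ls\EE.
\end{align}
\end{lem}

\begin{proof}
Since $t\ge0$ and $K_0$ has order $-2$, the real part of $\ip Fw$ gives
\begin{align}\label{en}
\nu\no{\nabla w}^2\ls\no w_{H^{-1}}^2+m^{-2}\EE^2.
\end{align}
In particular, $\nu\no{\nabla w}\ls\EE$. Now estimate the identity
\[
\lambda w=-\nabla\cdot(uw)+Z\Delta^{-1}w+\nu\Delta w-F
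\]
in $H^{-1}$. As $|\lambda|\ge m$, this yields $m\no w_{H^{-1}}\ls\EE$. Then \eqref{en} and \eqref{range} give $\no{\nabla w}\ls m\EE$.

Next, take the real part of $\ip F{\Delta w}$ and integrate by parts. The term with $\lambda$ has a favorable sign, so
\[
\nu\no{\Delta w}^2\ls\no{\nabla w}^2+\no w\no{\nabla w}+\no F\no{\Delta w}.
\]
Hence $\nu\no{\Delta w}\ls\nu^{1/2}m\EE+\no F\ls\EE/m$. Since $\no{Z\Delta^{-1}w}\ls\no w_{H^{-1}}\ls\EE/m$ and $|\lambda+im|\ls1/m$, the equation gives the bound on $(T-im)w$.
\end{proof}

\begin{lem}\label{iii}
There is a constant $C_2$ with the following property. Let $\delta>0$, and let $\ell$ be as in (J3). If $m$ is large, depending on $\delta$, and $w\perp V$, then $\no w\le C_2\delta\,\EE$.
\end{lem}

\begin{proof}
We estimate $w$ away from the jet, then its components on the jet with $j\ne m$ crests, and then the component with $m$ crests.

\textit{Step 1.} Outside $\{y\in I_0\}$ we have $m|w|\le\delta|\nabla w|+|(T-im)w|$. By \eqref{ap}, the $L^2$ norm of $w$ on this set is $\ls(\delta+m^{-2})\EE$.

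\textit{Step 2.} On $\NN$ write $w=(2\pi)^{-1/2}\sum_je^{ijx}w_j(y)$, so that $w_m=\iota^*w$. By \eqref{ap},
\begin{align}\label{sectors}
\sum_j\no{(j(1-W)-m)w_j}^2\ls m^{-2}\EE^2,\qquad\sum_j\no{w_j'}^2\ls m^2\EE^2.
\end{align}
For $j\ne m$, let $S_j$ be the set of $y\in I_0$ where
\[
|j(1-W)-m|\le m^{-1+1/(4N)}.
\]
It is empty if $j<m$, since $0\le W<1$ on $I_0$. If $j>m$, then $W\ge1/(2m+2)$ on $S_j$. Thus $|y|\gs m^{-1/(2N)}$ on $S_j$, and so $|jW'|\gs_\delta m^{1/(2N)}$ there by (J3). As $W$ is monotone on each half of $I_0$,
\[
|S_j|\ls_\delta m^{-1-1/(4N)}.
\]
On $S_j$ we use $\sup|w_j|^2\ls m\no{w_j}^2+m^{-1}\no{w_j'}^2$. On $I_0\setminus S_j$ we use the first bound in \eqref{sectors}. Summing over $j$,
\[
\sum_{j\ne m}\no{w_j}^2_{L^2(I_0)}\ls_\delta\big(m^{-1/(4N)}+m^{-1/(2N)}\big)\EE^2.
\]

\textit{Step 3.} By \eqref{sectors}, $\no{m^2Ww_m}\ls\EE$. Hence $\ph_0=\chi w_m$ belongs to $X$, and
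\[
\no{\ph_0}_*\ls\EE,\qquad\no{w_m-\ph_0}\ls m^{-2}\EE.
\]
Write $\ph_0=\ph_1+\ph_2$ with $\ph_1\in E$ and $\ph_2\perp E$. By \eqref{Ereg}, $\no{\ph_1}_*+\no{\ph_2}_*\ls\EE$. Since $w\perp V$,
\[
0=\ip w{J\ph_1}=\no{\ph_1}^2+O(m^{-1}\EE\no{\ph_1}).
\]
So $\no{\ph_1}\ls\EE/m$.

To estimate $\ph_2$, we pair the equation with $J\ph_2$:
\begin{align*}
\ip F{J\ph_2}={}&-i\ip w{(\HH-m-z/m)J\ph_2}-t\ip w{J\ph_2}\\
&+\ip w{K_0J\ph_2}-\nu\ip{\nabla w}{\nabla J\ph_2}.
\end{align*}
By \eqref{J1}, \eqref{range} and \eqref{ap}, the left side and the last two terms are $O(m^{-2}\EE^2)$. In the other two terms we use \eqref{J1}, \eqref{J2} and $t\le1/m$, and we replace $w_m$ by $\ph_0$. This is allowed because $\no{\QQ\ph_2}\ls\no{\ph_2}_*$. Since $\ph_1$ is orthogonal to $\ph_2$ and to $\QQ\ph_2$, we arrive at
\[
\frac im\ip{\ph_2}{(z-\QQ)\ph_2}-t\no{\ph_2}^2=O(m^{-2}\EE^2).
\]
On $E^\perp$ we have $z-\QQ\ge g$. The imaginary part therefore gives
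\[
\no{\ph_2}^2\ls(mg)^{-1}\EE^2\ls\rho\,\EE^2.
\]

Combining the three steps, $\no w\le(C\delta+o(1))\EE$ as $m\to\infty$, where $C$ does not depend on $\delta$ or $\ell$.
\end{proof}

\section{Proofs of Main Theorems}\label{proofs}
\begin{proof}[Proof of Theorem \ref{thm2D}]
Choose $N\ge\max\{2,1/(8\alpha)\}$. The constants $\gamma_0,\mu,C_1,C_2$ do not depend on $\delta$ or $\ell$. So we may fix $\delta$ such that $\delta_1=C_2\delta$ satisfies the two conditions of Lemma \ref{count}, and then fix $\ell$ as in (J3). This determines $u$.

Let $\nu$ be small. There are $\sim\nu^{-1/4}$ integers $m$ satisfying \eqref{range}, and their rectangles $\RR_m$ are disjoint. By Lemmas \ref{count}, \ref{cluster}, \ref{iandii} and \ref{iii}, the interior of each one contains $\gs m^{1-1/N}$ eigenvalues. These have positive real part. Thus
\[
\ind(u,\nu)\gs\nu^{-1/2+1/(4N)}.
\]

We claim that $B(u,u)\ne0$. Otherwise $\omega=\omega(y)$ on $\NN$ near $\Gamma$, and $\beta=-\omega'(y)\xi_1$. Let $M(\sigma)$ be the average of $|dx+\sigma\,dy|^{-2}$ over $\Gamma$. Then \eqref{symbols} and \eqref{qgamma} give
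\[
q=-\omega'(0)M,\qquad\gamma=-\tfrac12\omega''(0)M'.
\]
So $\gamma$ vanishes at any positive maximum of $q$, which contradicts the choice of $\phi$.

Hence $G\sim\nu^{-2}$, and \eqref{ind2D} follows. Finally, \eqref{located} is \eqref{ap} with $F=0$ and $m\sim G^{1/8}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Integration by parts gives
\[
|\ip{K_0w}w|\le C\no{\nabla^2\omega}_{L^\infty}\no{\nabla\Delta^{-1}w}^2
\]
for mean-zero $w$. Let $w_1,\dots,w_d$ be an orthonormal basis of the unstable subspace of $\LL$. The trace of $\LL$ on this subspace has nonnegative real part, so
\[
\nu\sum_j\no{\nabla w_j}^2\le C\no{\nabla^2\omega}_{L^\infty}\sum_j\no{\nabla\Delta^{-1}w_j}^2.
\]
The $j$-th positive eigenvalue of $-\Delta$ on $\T^2$ is comparable to $j$. By the min-max principle, the sum on the left is $\gs d^2$ and the sum on the right is $\ls\log(d+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3D}]
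Put $h=\nu^{1/2}$.

\textit{Step 1: the flow.} Let $r\ne1$ be close to $1$. Set $\varrho=\frac12(x_1^2/r+rx_2^2)$ and
\[
u=\Omega(\varrho)\,(-rx_2,\ x_1/r,\ 0)\quad\text{on }(-\pi,\pi]^3.
\]
Here $\Omega$ is of Gevrey class $2$, equals $1$ for $\varrho\le1/2$, is strictly decreasing on $[1/2,1]$, and vanishes for $\varrho\ge1$. Then $u$ is divergence-free and mean-zero, and $|\hat u(k)|\le Ce^{-c|k|^{1/2}}$. So we can take $u_\nu=P_\kap u$ with $\kap\sim\log^2(1/\nu)$ and $\no{u_\nu-u}_{C^1}\le\nu$. With the force \eqref{force} for $u_\nu$, assertion (1) holds, and $\lambda_\veps\sim h$.

Let $S(t)$ be the semigroup of the linearization at $u_\nu$. Its solutions, and those of the adjoint equation, satisfy the energy inequalities
\[
\frac d{dt}\no v_{H^s}^2+2h^2\no{\nabla v}_{H^s}^2\le C_s\no v_{H^s}^2.
\]
Therefore $\no{S(t)}\le e^{Ct}$. Moreover, for $t\ge1$, $S(t)$ and $S(t)^*$ map $L^2$ to $H^4$ with norm at most $C_th^{-4}$. It follows that the $j$-th singular value of $S(2\pi)$ is $\ls\min\{1,(h^3j)^{-4/3}\}$. Let $\mu_j=e^{2\pi\lambda_j}$ be the eigenvalues of $S(2\pi)$. By Weyl's inequality (cf. \cite{simon}),
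\begin{align}\label{weyl}
\sum_j|\mu_j|\le C_3h^{-3}.
\end{align}
This proves that $\ind(u_\nu,\nu)\ls h^{-3}$.

\textit{Step 2: a trace formula.} Fix $t\ge1$, and let $X_s$ be the flow map of $u$. Given $k\in\Z^3\setminus\{0\}$ and a real unit vector $a\perp k$, put $\Theta=k\cdot X_{-s}(x)$ and $\xi=\nabla\Theta$. Let $b$ solve
\begin{align}\label{amp}
(\partial_s+u\cdot\nabla)b=-(b\cdot\nabla)u+\frac{2\,\xi\cdot((b\cdot\nabla)u)}{|\xi|^2}\,\xi-\nu|\xi|^2b,\qquad b|_{s=0}=a.
\end{align}
Then $b\perp\xi$ for all $s$. Suppose that $R^{-1}\le h|k|\le R$. On $[0,t]$ we then have $|\xi|\sim h^{-1}$, and $b$ and $h\xi$ are bounded with all their derivatives, uniformly in $h$. The field
\[
v=\curl\big(i|\xi|^{-2}(\xi\times b)\,e^{i\Theta}\big)=(b+O(h))e^{i\Theta}
\]
is divergence-free and equals $ae^{ik\cdot x}$ at $s=0$. Insert it in the equation linearized at $u$. By \eqref{amp}, what remains is a smooth multiple of $\xi e^{i\Theta}$ of size $O(1)$, plus $O(h)$. This is a gradient up to $O(h)$. Replacing $u$ by $u_\nu$ adds $O(\nu/h)=O(h)$. Hence
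\[
\no{S(t)(ae^{ik\cdot x})-b(t)e^{i\Theta(t)}}\le C_{t,R}\,h.
\]

Let $\mathcal T(x,hk)$ be the sum of $a\cdot b(x,t)$ over an orthonormal basis of vectors $a$ in $k^\perp$. As a function of $(x,\zeta)$, $\mathcal T$ is independent of $h$, continuous for $\zeta\ne0$, and bounded by $C_te^{-c_t|\zeta|^2}$. We compute the trace of $S(t)$ in the Fourier basis. The modes with $h|k|<R^{-1}$ contribute $O_t(R^{-3}h^{-3})$. Those with $h|k|>R$ contribute $O_t(R^{-1}h^{-3})$, since the smoothing bound for $S(t)^*$ gives $\no{S(t)(ae^{ik\cdot x})}\ls_t(h|k|)^{-4}$. Letting $h\to0$ and then $R\to\infty$, we find
\[
h^3\tr S(t)=\frac1{(2\pi)^3}\int_{\T^3}h^3\sum_{k\ne0}\mathcal T(x,hk)\,e^{ik\cdot(X_{-t}(x)-x)}\,dx+o(1).
\]
If $X_t(x)=x$, the integrand is a Riemann sum. Otherwise it tends to zero, as one sees by shifting $k$ by a coordinate vector for which the exponential changes. By dominated convergence,
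\begin{align}\label{trace}
\lim_{h\to0}h^3\tr S(t)=\frac1{(2\pi)^3}\int_{\{X_t(x)=x\}}\int_{\R^3}\mathcal T(x,\zeta)\,d\zeta\,dx.
\end{align}

\textit{Step 3: the fixed points.} Take $t=2\pi p$ with $p$ even. Up to a null set, the fixed points of $X_t$ are those with $\varrho<1/2$ or $\varrho>1$. Where $\varrho>1$, we have $\mathcal T=2e^{-t|\zeta|^2}>0$.

Where $\varrho<1/2$, $\nabla u$ is a constant matrix and $\xi$ is $2\pi$-periodic in time. So
\[
\mathcal T=e^{-p\,Q(\zeta)}\tr M(\zeta)^p.
\]
Here $Q(\zeta)=\int_0^{2\pi}|h\xi|^2ds$ is a positive definite quadratic form, and $M(\zeta)$ is the period map of \eqref{amp} on $\zeta^\perp$ without the viscous term. The map $M(\zeta)$ is real and homogeneous of degree zero in $\zeta$. It has determinant one, because $\xi\cdot(b_1\times b_2)$ is conserved for any two inviscid solutions. Hence $\tr M(\zeta)^p\ge-2$.

The elliptical instability \cite{bayly,wal} is the statement that, for $r\ne1$ close to $1$, $M(\zeta)$ has an eigenvalue of modulus greater than one for some $\zeta$. By continuity there is $c>0$ such that $\tr M(\zeta)^p\ge e^{2cp}$ on an open cone, for all even $p$. The part of this cone where $Q\le c$ has positive measure. Consequently, the right side of \eqref{trace} is at least $c'e^{cp}-C$, with $c'>0$ and $C$ independent of $p$.

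Fix $p$ so that this exceeds $C_3+2$. By Lidskii's theorem, $\tr S(2\pi p)=\sum_j\mu_j^p$. By \eqref{weyl}, the terms with $|\mu_j|\le1$ contribute at most $C_3h^{-3}$. Each of the others has modulus at most $e^{2\pi Cp}$. So for small $h$ there are at least $e^{-2\pi Cp}h^{-3}$ of the others, which proves (2).
\end{proof}

\section{Appendix}
It remains to supply the geometry of the jet.

\begin{prop}\label{exist}
There exists an amplifying trigonometric polynomial.
\end{prop}

\begin{proof}
We first construct a smooth amplifying function, for which $\Gamma$ is the unit circle. In polar coordinates $(r,\vartheta)$, start from $x=-\vartheta$ and $y=(r^2-1)/2$. Then $\{x,y\}=1$, and $dx,dy$ are orthonormal on $\Gamma$.

We will change coordinates three times. Given an integer $j\ge2$ and a smooth periodic function $\Sigma(x)$, put $e=\Sigma'$. The time-one map of the Hamiltonian system $\dot x=-j\Sigma y^{j-1}$, $\dot y=ey^j$ preserves area and fixes $\Gamma$ pointwise. It gives new coordinates near $\Gamma$,
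\[
\tilde x=x-j\Sigma(x)y^{j-1}+O(y^{2j-2}),\qquad\tilde y=y+e(x)y^j+O(y^{2j-1}),
\]
with $\{\tilde x,\tilde y\}=1$. After each change we drop the tildes. An overline will denote the mean in $x$.

First take $j=2$ and $\Sigma=\frac12\sin x$. In the new coordinates we have, on $\Gamma$,
\[
|dy|=1,\qquad|dx+\sigma\,dy|^{-2}=\Lambda(\sigma-\sin x),\qquad\text{where }\Lambda(s)=\frac1{1+s^2}.
\]
A change with $j\ge3$ does not alter $dx$ or $dy$ on $\Gamma$. It affects \eqref{qgamma} only through $\omega=-\Delta y$, to which it adds
\[
-j(j-1)e(x)y^{j-2}+O(y^{j-1}).
\]

Next take $j=3$. This adds $6e\xi_1$ to $\beta$ on $\Gamma$. So it adds $6\,\overline{e\,\Lambda(\sigma-\sin x)}$ to $q(\sigma)$. Since $\Lambda(1-s)$ is strictly increasing for $|s|\le1$, we have $\overline{\sin x\,\Lambda(1-\sin x)}>0$. Taking $e$ to be a large multiple of $\sin x$, we obtain $q(1)>0$. The function
\[
q(\sigma)=\overline{(\omega_x\sigma-\omega_y)\,\Lambda(\sigma-\sin x)}
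\]
is real-analytic and tends to zero at infinity. It therefore attains its positive maximum at finitely many points $\sigma_1,\dots,\sigma_d$.

Finally take $j=4$. This adds $24e\,y\,\xi_1+O(y^2)$ to $\beta$, and so leaves $q$ unchanged. On $\Gamma$ it adds $-24e\,\xi_1\partial_{\xi_2}$ to $\mathsf H_\beta$. By \eqref{symbols}, it adds
\[
12\,\overline{e\,\Lambda'(\sigma-\sin x)}
\]
to $\gamma(\sigma)$. The rational functions $1,\Lambda'(\sigma_1-s),\dots,\Lambda'(\sigma_d-s)$ are linearly independent on $[-1,1]$, because their poles are distinct. Hence there is a smooth $e$ with $\overline e=0$ and $\overline{e\,\Lambda'(\sigma_i-\sin x)}=1$ for all $i$. A large multiple of this $e$ makes $\gamma(\sigma_i)>0$ for all $i$.

Let $\phi_*$ be a smooth function on $\T^2$ that equals the final $y$ near $\Gamma$ and vanishes only on $\Gamma$. It is amplifying. Take trigonometric polynomials that converge to $\phi_*$ in $C^\infty$. Eventually their zero sets are regular simple closed curves. Their action-angle coordinates, with the angle measured from the curve $x=0$, converge in $C^\infty$ to $(x,y)$. Since $k_1$ and $k_0$ are homogeneous of negative degree, the corresponding functions $q$ and $\gamma$ converge uniformly on $\R$. The limiting pair satisfies $q_0>0$ and an inequality of the form \eqref{gq}. Hence the approximating polynomials are eventually amplifying.
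\end{proof}

\begin{thebibliography}{99}

\bibitem{ad} A.~Alexakis and C.R.~Doering. Energy and enstrophy dissipation in steady state 2d turbulence. {\it Phys. Lett. A}, 359:652--657, 2006.

\bibitem{arnold} V.I.~Arnold. Kolmogorov's hydrodynamic attractors. {\it Proc. Roy. Soc. London A}, 434:19--22, 1991.

\bibitem{bv1} A.V.~Babin and M.I.~Vishik. Attractors of partial differential evolution equations and estimates of their dimension. {\it Russian Math. Surveys}, 38(4):151--213, 1983.

\bibitem{bv2} A.V.~Babin and M.I.~Vishik. {\it Attractors of Evolution Equations}. North-Holland, 1992.

\bibitem{bayly} B.J.~Bayly. Three-dimensional instability of elliptical flow. {\it Phys. Rev. Lett.}, 57:2160--2163, 1986.

\bibitem{bjmt} A.~Biswas, M.S.~Jolly, V.~Martinez, and E.S.~Titi. Dissipative length scale estimates for turbulent flows - a Wiener algebra approach. arXiv:1310.3496, 2013.

\bibitem{cft1} P.~Constantin, C.~Foias, and R.~Temam. Attractors representing turbulent flows. {\it Mem. Amer. Math. Soc.}, 53(314), 1985.

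\bibitem{cft2} P.~Constantin, C.~Foias, and R.~Temam. On the dimension of the attractors in two-dimensional turbulence. {\it Physica D}, 30:284--296, 1988.

\bibitem{dt} C.R.~Doering and E.S.~Titi. Exponential decay rate of the power spectrum for solutions of the Navier-Stokes equations. {\it Phys. Fluids}, 7:1384--1390, 1995.

\bibitem{fjmr} C.~Foias, M.S.~Jolly, O.P.~Manley, and R.~Rosa. Statistical estimates for the Navier-Stokes equations and the Kraichnan theory of 2-D fully developed turbulence. {\it J. Stat. Phys.}, 108:591--645, 2002.

\bibitem{fmrt} C.~Foias, O.P.~Manley, R.~Rosa, and R.~Temam. {\it Navier-Stokes Equations and Turbulence}. Cambridge University Press, 2001.

\bibitem{ft} C.~Foias and R.~Temam. Gevrey class regularity for the solutions of the Navier-Stokes equations. {\it J. Funct. Anal.}, 87:359--369, 1989.

\bibitem{fv} S.~Friedlander and M.M.~Vishik. Instability criteria for the flow of an inviscid incompressible fluid. {\it Phys. Rev. Lett.}, 66:2204--2206, 1991.

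\bibitem{kraich} R.H.~Kraichnan. Inertial ranges in two-dimensional turbulence. {\it Phys. Fluids}, 10:1417--1423, 1967.

\bibitem{kuka} I.~Kukavica. On the dissipative scale for the Navier-Stokes equation. {\it Indiana Univ. Math. J.}, 47:1129--1154, 1998.

\bibitem{ll} L.D.~Landau and E.M.~Lifshitz. {\it Fluid Mechanics}. Pergamon Press, 1959.

\bibitem{lh} A.~Lifschitz and E.~Hameiri. Local stability conditions in fluid dynamics. {\it Phys. Fluids A}, 3:2644--2651, 1991.

\bibitem{liu} V.X.~Liu. A sharp lower bound for the Hausdorff dimension of the global attractors of the 2D Navier-Stokes equations. {\it Comm. Math. Phys.}, 158:327--339, 1993.

\bibitem{mar} C.~Marchioro. An example of absence of turbulence for any Reynolds number. {\it Comm. Math. Phys.}, 105:99--106, 1986.

\bibitem{ms} L.D.~Meshalkin and Ya.G.~Sinai. Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid. {\it J. Appl. Math. Mech.}, 25:1700--1705, 1961.

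\bibitem{mgv} R.~Mukherjee, J.D.~Gibbon, and D.~Vincenzi. Forcing regimes in the two-dimensional Navier-Stokes equations. arXiv:2512.15188, 2025.

\bibitem{sf} R.~Shvydkoy and S.~Friedlander. The unstable spectrum of the Navier-Stokes operator in the limit of vanishing viscosity. {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 25:713--724, 2008.

\bibitem{simon} B.~Simon. {\it Trace Ideals and Their Applications}. 2nd ed., American Mathematical Society, 2005.

\bibitem{stef} P.~Stefanov. Quasimodes and resonances: sharp lower bounds. {\it Duke Math. J.}, 99:75--92, 1999.

\bibitem{tsc} C.V.~Tran, T.G.~Shepherd, and H.-R.~Cho. Extensivity of two-dimensional turbulence. {\it Physica D}, 192:187--195, 2004.

\bibitem{wal} F.~Waleffe. On the three-dimensional instability of strained vortices. {\it Phys. Fluids A}, 2:76--80, 1990.

\bibitem{yr} W.R.~Young and P.B.~Rhines. Rossby wave action, enstrophy and energy in forced mean flows. {\it Geophys. Astrophys. Fluid Dyn.}, 15:39--52, 1980.

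\bibitem{zworski} M.~Zworski. {\it Semiclassical Analysis}. American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
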